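\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{probl}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\GG}{\mathbf G}
\renewcommand{\P}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1.} }

\title{The ``Budapester Programm'' in Every Dimension:\\
Rich Isometries and Non-congruent Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
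\maketitle

\begin{abstract}\noindent
Elekes asked how many elements of a transformation group $G$ of $\R^d$
can move an $N$-point set so that it meets its original position in a
proper $d$-dimensional set of at least $k$ points. He expected a bound of
the form $O(N^\alpha/k^{\alpha-1})$. We prove such a bound for every
algebraic transformation group, with $\alpha=2\dim G/d$ for the classical
geometries. For isometries the answer is $\Theta(N^{d+1}/k^d)$ in every
dimension; in the plane this is the order found by Guth and Katz. We also
prove that a proper $d$-dimensional set spans $\Omega(N^d)$ non-congruent
$d$-simplices, which is again best possible.
\end{abstract}

\section{Introduction}

\subsection{History: the programme of Elekes.}

For Klein, a geometry is a space together with a group. Elekes \cite{El}
proposed a finite counterpart of this view, ``Das Budapester Programm'':
given a group $G$ acting on $\R^d$ and a set $\P$ of $N$ points, count
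the \emph{$k$-rich} $\phi\in G$, those with $|\phi(\P)\cap\P|\ge k$.
Intersections that lie in a flat can make the count infinite. He
excluded them, and similar degeneracies, as follows.

\begin{defn}
A set of hyperplanes \emph{separates} a finite set $S\subset\R^d$ if the
points of $S$ lie in different open cells of the arrangement. We call $S$
\emph{proper $d$-dimensional up to $C$}, or just \emph{proper}, if
$C|S|^{1/d}$ hyperplanes suffice for this.
\end{defn}

The constant $C$ is fixed throughout. Products $A_1\times\dots\times A_d$
with factors of equal size are proper. So are the sets $S$ with mutual
distances at least $1$ in a cube of volume $O(|S|)$.

Let $f_G^d(N,k)$ be the maximum, over proper $N$-point sets $\P$, of the
number of $k$-rich $\phi\in G$ for which $\phi(\P)\cap\P$ is proper.
The aim of the programme is to bound this function sharply.

\begin{probl}[the Meta-problem of \cite{El}]\label{Meta}
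Does every reasonable group $G$ have an exponent $\alpha>1$ with
$f_G^d(N,k)=O(N^\alpha/k^{\alpha-1})$?
\end{probl}

\subsection{The answer.}

It does, if ``reasonable'' is read as ``algebraic'', and $\P$ itself need
not be proper (Theorem~\ref{MainThm}). The main issue is the value of
$\alpha$. If the images of $b$ points determine $\phi$ up to finitely many
choices, then counting pairs of $b$-tuples suggests $\alpha=2b$. We show
that, in the classical geometries, $b$ can be replaced by the fraction
$\dim G/d$. For isometries this lowers the exponent from $2d$ to $d+1$,
which is the true value (Theorem~\ref{IsoThm}). The same method gives the
sharp lower bound on the number of non-congruent simplices in a proper
set (Theorem~\ref{SimplexThm}).

\subsection{More history: known results.}

On the line the exponents $4$ and $6$, for affine and projective maps,
come from planar incidence bounds; see \cite{El}. Solymosi and Tardos
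\cite{SoTar} proved the same bounds over $\C$. Elekes \cite{El} settled
the affine group of the plane for $k\ge cN$. Solymosi and Tao \cite{SoTao}
treated affine maps of $\R^d$ no two of which agree on a line.

Isometries matter most, because of their link to distinct distances
\cite{ES}. Guth and Katz \cite{GK} proved that any $N$ points of the
plane have $O(N^3/k^2)$ $k$-rich isometries, for all $k\ge2$. The
distinct distances problem has recently been solved in $\R^3$, up to a
factor $N^{o(1)}$, by Tidor, Yu and Zakharov \cite{TYZa}, and in every
dimension $d\ge3$ in the preprint \cite{OA}. As far as we know, however,
no sharp bound on rich isometries was available for any $d\ge3$. The proof
in \cite{TYZa} uses the bound $O(N^3k^{-3/2}\log^{3/2}N)$, valid for
$k\gg N^{2/3}$ under non-concentration hypotheses on $\P\subset\R^3$.
Its authors do not expect this to be tight.

\medskip
Implied constants depend only on $d$, $G$ and $C$.

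\section{Isometries of $\R^d$.}

In this section $d\ge2$.

\subsection{Rich isometries.}

\begin{thm}\label{IsoThm}
Let $\P\subset\R^d$ be an arbitrary set of $N$ points and let
$k\ge k_0(d,C)$. Then
\[
\#\{\phi\text{ isometry}\ ;\ \phi(\P)\cap\P\text{ is proper},\
|\phi(\P)\cap\P|\ge k\}=O\Bigl(\frac{N^{d+1}}{k^d}\Bigr).
\]
If $C\ge C_0(d)$ and $k\le c(d)N$, then this order is attained by a proper
set $\P$, so that $f_G^d(N,k)=\Theta(N^{d+1}/k^d)$ for the group $G$ of
isometries.
\end{thm}

The upper bound is a case of Theorem~\ref{MainThm}, and the lower bound is
Example~\ref{GridExa}. For bounded $k$ the right hypothesis is simply
that the intersection spans $\R^d$.

\begin{prop}\label{SpanProp}
For any $N$-point set $\P\subset\R^d$ there are $O(N^{d+1})$ isometries
$\phi$ for which $\phi(\P)\cap\P$ is contained in no hyperplane.
\end{prop}

We prove this in Section~\ref{BalSect}. We claim little credit for it,
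since in Cayley coordinates it is a hypergraph joints problem of the kind
solved by Chao and Yu \cite{CY}. For large $k$, spanning cannot replace
properness (Example~\ref{LenzExa}).

\subsection{Non-congruent simplices.}

The cubic grid of $N$ points spans only $O(N^d)$ different $d$-simplices
up to translation. No proper set does substantially better, even with all
isometries at its disposal.

\begin{thm}\label{SimplexThm}
Every proper $d$-dimensional set of $N\ge N_0(d,C)$ points spans
$\Omega(N^d)$ pairwise non-congruent, non-degenerate $d$-simplices.
\end{thm}

For $d=2$ Rudnev \cite{Ru} proved this without assuming properness, with
degenerate triangles allowed. Theorem~\ref{SimplexThm} does not follow
from Theorem~\ref{IsoThm}, since its proof has to count isometries whose
intersections are far from proper. We have not been able to remove the
hypothesis on $\P$.

\begin{conj}
Every set of $N$ points in $\R^d$ contains $\Omega(N^d)$ pairwise
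non-congruent $(d+1)$-tuples, degenerate ones included.
\end{conj}

\section{All algebraic groups.}

\begin{defn}
Let $\GG$ be a complex linear algebraic group of positive dimension. Let
it act, with finite kernel, on a variety which contains $\C^d$ as a dense
open subset, all of this being defined over $\R$. The group $G$ of real
points of $\GG$ is an \emph{algebraic transformation group} of $\R^d$.
\end{defn}

Every algebraic subgroup of the projective group is of this kind. So is
the M\"obius group, which acts on a quadric.

The set $\{(\phi,p)\in\GG\times\C^d\,;\,\phi(p)\in\C^d\}$ is open. It is
therefore covered by finitely many \emph{charts} $\{A_0\ne0\}$, on each
of which
\begin{equation}\label{ChartEq}
\phi(p)=\bigl(A_1(\phi,p),\dots,A_d(\phi,p)\bigr)/A_0(\phi,p)
\end{equation}
with real polynomials $A_i$.

We regard the complex Lie algebra $\g$ of $\GG$ as a space of polynomial
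vector fields on $\C^d$. For a subspace $W\subset\g$ put
\[
W(p)=\{\xi(p)\,;\,\xi\in W\},\qquad \rk W=\max_p\dim W(p),
\]
and define
\[
\mu=\max_{W\ne0}\frac{\dim W}{\rk W}\ge1,\qquad \alpha(G)=2\mu .
\]

\begin{thm}[Main Theorem]\label{MainThm}
Let $G$ be an algebraic transformation group of $\R^d$ and
$\alpha=\alpha(G)$. For every set $\P\subset\R^d$ of $N$ points and every
$k\ge k_0(G,C)$, the number of $\phi\in G$ for which $\phi(\P)\cap\P$
contains a proper set of at least $k$ points is
\[
O\Bigl(\frac{N^\alpha}{k^{\alpha-1}}\Bigr).
\]
\end{thm}

The exponent is computed by the usual Harder--Narasimhan argument. Call
$W$ \emph{critical} if $\dim W=\mu\rk W$; this includes $W=0$.

\begin{prop}\label{CritProp}
Sums and intersections of critical subspaces are critical. If every
non-zero ideal of the real Lie algebra of $G$ has rank $d$, then
$\alpha(G)=2\dim G/d$.
\end{prop}

\begin{proof}
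Evaluation at a generic point gives
$\rk(W+W')+\rk(W\cap W')\le\rk W+\rk W'$. Hence the non-negative function
$\mu\rk W-\dim W$ is submodular, and its zeros are closed under sums and
intersections. The largest critical subspace is unique, so it is
invariant under $\GG$ and under complex conjugation. Thus it is the
complexification of a non-zero real ideal. If that ideal has rank $d$,
then $\mu\le\dim G/d$. The choice $W=\g$ gives the reverse inequality.
\end{proof}

The hypothesis holds for a simple group with an open orbit. It also holds
for an affine group which contains all translations and whose linear part
has an irreducible Lie algebra, since then every non-zero ideal contains
the translations. We get the following values for $d\ge2$.
\[
\begin{array}{l|c||l|c}
G&\alpha(G)&G&\alpha(G)\\ \hline
\text{Euclidean isometries}&d+1&\text{M\"obius}&d+3+2/d\\
\text{hyperbolic isometries}&d+1&\text{affine}&2d+2\\
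\text{similarities}&d+1+2/d&\text{projective}&2d+4\\
\text{affine symplectic}&d+3&&
\end{array}
\]
The affine exponent is the one conjectured in \cite{El}. The affine and
projective entries are the easy ones: there $\dim G/d$ points determine
the map, and Lemma~\ref{JointsLem} could be replaced by a direct count.

\begin{probl}
For which groups is $\alpha(G)$ the least possible exponent in
Problem~\ref{Meta}? We do not know the answer for the similarities of
$\R^3$.
\end{probl}

\section{Examples.}

\begin{exa}\label{GridExa}
For $k\le c(d)N$ the cubic grid has $\Omega(N^{d+1}/k^d)$ isometries
$\phi$ for which $\phi(\P)\cap\P$ has at least $k$ points and is proper
up to a constant $C_0(d)$.
\end{exa}

\begin{proof}
Take $N$ points with $\{1,\dots,m\}^d\subset\P\subset\{1,\dots,m+1\}^d$.
Let $Q\ge2$ be an integer with $Q^2\le N$, and put $\rho=\eps Q^{2/d}$
with a small $\eps=\eps(d)$.

Choose an integer $\ell\in[Q,2Q]$, a unit $c$ modulo $\ell$, and vectors
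$a=(1,0,a_3,\dots,a_d)$ and $b=(0,1,b_3,\dots,b_d)$ modulo $\ell$. Let
$A$ be the skew-symmetric matrix whose entries above the diagonal lie in
$[0,1)$ and for which $\ell A\equiv c(ab^T-ba^T)\pmod\ell$. The first two
rows of $A$ determine all the parameters. Writing $u(\ell)$ for Euler's
function, we get $\sum_\ell u(\ell)\ell^{2d-4}=\Omega(Q^{2d-2})$
matrices. The lattice
\[
L_A=\{z\in\Z^d\,;\,Az\in\Z^d\}
=\{z\in\Z^d\,;\,a\cdot z\equiv b\cdot z\equiv0\ (\mathrm{mod}\ \ell)\}
\]
has index $\ell^2$.

Discard $A$ if $L_A$ has a non-zero vector of length at most $\rho$. For
$d=2$ this never happens. For $d\ge3$ fix $z$ and let
$e=\gcd(z_3,\dots,z_d,\ell)$. Then $z\in L_A$ is possible only if
$z\in e\Z^d$, and in that case it holds for a fraction $(e/\ell)^2$ of the
pairs $a,b$. So for each $\ell$ we discard at most
\[
u(\ell)\ell^{2d-4}\sum_{e\mid\ell}\Bigl(\frac{3\rho}e\Bigr)^d
\frac{e^2}{\ell^2}
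\le(3\eps)^d\ell^{2d-4}\,u(\ell)\sum_{e\mid\ell}\frac1e
\le(3\eps)^d\ell^{2d-3}
\]
matrices, and $\Omega(Q^{2d-2})$ remain in all. They give distinct
rotations $\gamma=(I+A)(I-A)^{-1}$.

For grid points $p,q$ at distance at least $m/8$ from the boundary of
$[1,m]^d$, let $\phi(x)=\gamma(x-p)+q$. It maps $p+(I-A)z$ to $q+(I+A)z$.
Both points are in $\P$ if $z\in L_A$ and $\|z\|_\infty\le m/(8d)$. By the
pigeonhole principle there are $\Omega(N/Q^2)$ such $z$.

On the other hand, if $v$ and $\gamma v$ are non-zero integer vectors,
then $z=v+\gamma v=2(I-A)^{-1}v$ is non-zero and $Az=\gamma v-v$. Hence
$z\in L_A$, and $|v|>\rho/2$. Consequently $O(m/\rho)$ axis-parallel
hyperplanes separate $\phi(\P)\cap\P$. So this set is proper and has
$\Theta(N/Q^2)$ points.

In particular each $\phi$ comes from $O(N/Q^2)$ pairs $p,q$. We have found
$\Omega(Q^{2d-2}\cdot NQ^2)$ isometries. It remains to let $Q$ be a small
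constant multiple of $\sqrt{N/k}$.
\end{proof}

\begin{exa}\label{LenzExa}
Let $d=2r\ge4$. As in Lenz's construction, place $r$ regular $(N/r)$-gons
around the origin, in mutually orthogonal planes. This set spans $\R^d$
and has at least $(N/r)^r$ symmetries. For $k=N$ the bound of
Theorem~\ref{IsoThm} would be $O(N)$.
\end{exa}

\section{Lemmata and the proofs.}

\subsection{Arrangements and polynomials.}

The \emph{cells} of a real polynomial $f$ are the connected components of
the complement of its zero set $Z(f)$. We use four known facts; in them
$t,r\ge1$.
\begin{itemize}
\item[(F1)] If $f$ has degree at most $t$ on $\R^j$, then $f$ has $O(t^j)$
cells and $Z(f)$ has $O(t^j)$ components \cite{Mi,Wa}.
\item[(F2)] For any $N$ points of $\R^d$ there is an $f\ne0$ of degree at
most $t$ each of whose cells contains $O(N/t^d)$ of them \cite{GK}. For
any $s$ hyperplanes there is an $f\ne0$ of degree at most $t$ each of
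whose cells meets $O(s/t)$ of them \cite{Gu15}.
\item[(F3)] For any $s$ hyperplanes, $\R^j$ can be covered by $O(r^j)$
closed, possibly unbounded simplices, the interior of each of which meets
at most $s/r$ of the hyperplanes \cite{CF}.
\item[(F4)] In an arrangement of $s$ hyperplanes in $\R^d$, the cells met
by any given hyperplane have $O((s+1)^{d-1})$ vertices in all
\cite{ESS}.
\end{itemize}

\begin{lem}\label{HypLem}
If $s\ge1$ hyperplanes separate $S\subset\R^d$, then $|S|=O(s^d)$.
Moreover $|S\cap Z(f)|=O\bigl(t(s+t)^{d-1}\bigr)$ for every $f\ne0$ of
degree at most $t$.
\end{lem}

\begin{proof}
The first claim is the bound on the number of cells. For the second,
perturb the hyperplanes into general position, with no vertex on $Z(f)$.
For each cell that meets $Z(f)$, take a relatively open face $\sigma$ of
its closure which meets $Z(f)$ and has least dimension $j$. Then $j\ge1$.
The boundary of $\sigma$ misses $Z(f)$, so $\sigma$ contains a whole
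component of the intersection of $Z(f)$ with the $j$-flat spanned by
$\sigma$. There are at most $s^{d-j}$ such flats, each with $O(t^j)$
components by (F1), and a face belongs to at most $2^d$ cells. Sum over
$1\le j\le d$.
\end{proof}

\subsection{The ``Box Lemma''.}

Let $T$ be a complex vector space of dimension $n$. A \emph{box} in $T$
is a complete flag $0=W_0\subset W_1\subset\dots\subset W_n=T$ together
with numbers $0<\lambda_1\le\dots\le\lambda_n\le1$. The \emph{volume} of a
subspace $U$ is
\[
\vol(U)=\prod_{i\,:\ U\cap W_i\ne U\cap W_{i-1}}\lambda_i .
\]
The next lemma places a box at each point of a finite set. The boxes are
large, and yet every subvariety meets them as if they were disjoint. It is
a discrete relative of Guth's visibility lemma \cite{Gu10} and of Zhang's
work on multijoints \cite{Zh}. The ``handicaps'' in Step~1 are an idea of
Yu and Zhao \cite{YZ}, which was extended to varieties in \cite{TYZh}.

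\begin{lem}[Box Lemma]\label{BoxLem}
Let $V$ be a smooth complex affine variety of pure dimension $n\ge1$, and
let $J\subset V$ be finite and non-empty. There are boxes in the tangent
spaces $T_gV$, $g\in J$, such that
\begin{itemize}
\item[(i)] $\vol(T_gV)\ge c_n/|J|$ for all $g\in J$, where
$c_n=1/(4^nn!)$;
\item[(ii)] $\sum_{g\in J\cap F}\vol(T_gF)\le\deg F$ for every smooth
closed subvariety $F\subset V$ of pure dimension.
\end{itemize}
\end{lem}

\begin{proof}
Fix a linear map $\pi$ from the ambient space to $\C^n$ which is injective
on $J$ and on every $T_gV$, $g\in J$. We identify $T_gV$ with $\C^n$
through $\pi$. For a polynomial $f$ on $\C^n$ let $\ord_gf$ be its order
of vanishing at $\pi g$.

\step1 Let $a=(a_g)_{g\in J}$ be integers, the handicaps, and let $D$ be a
degree. For $\omega\in\Z$ put
\[
R_\omega=\{f\,;\ \deg f\le D,\ \ord_hf\ge\omega+a_h\text{ for all }h\in J\}.
\]
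Let $B_{g,s}$ be the space of homogeneous parts of degree $s$ in the Taylor
expansions at $\pi g$ of the members of $R_{s-a_g}$. Put
$B_g=B_g(a,D)=\bigoplus_{s\ge0}B_{g,s}$. These spaces have four
properties.
\begin{itemize}
\item[(a)] Some $g$ is \emph{large}, meaning that
$\dim B_g\ge D^n/(n!|J|)$. Indeed, $R_\omega/R_{\omega+1}$ embeds in
$\bigoplus_gB_{g,\omega+a_g}$, so $\sum_g\dim B_g\ge\binom{D+n}n$.
\item[(b)] Lowering $a_h$ for some $h\ne g$ does not shrink $B_g$.
\item[(c)] If $a_h-a_g>D$ for some $h$, then $B_g=0$.
\item[(d)] If $a'$ arises from $a$ by raising $a_g$ by one, then
$B_g(a',D)\subset B_g(a,D+|J|)$. To see this, multiply by a polynomial of
degree at most $|J|$ which equals $1$ at $\pi g$ and vanishes on the rest
of $\pi J$.
\end{itemize}
Start from $a=0$ and repeatedly lower the handicap of a large point by
one. As long as some handicap is still $0$, none falls below $-D-1$,
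by (c). So we reach a vector $a$ in which every handicap has been lowered.
By (b), any given $g$ would be large if its own last lowering were undone.
We now fix this $a$ and replace the degree $D$ by $E=D+|J|$ in the
definitions of $R_\omega$ and $B_g$. By (d),
\begin{equation}\label{LargeEq}
\dim B_g\ge D^n/(n!|J|)\qquad\text{for all }g\in J.
\end{equation}

\step2 Differentiation maps $R_\omega$ into $R_{\omega-1}$, so $B_g$ is
closed under differentiation. In particular $1\in B_g$. For $v\ne0$ let
$s(v)$ be the largest $s$ such that some member of $B_{g,s}$ does not
vanish at $v$. Applying $\partial_v$, we see that there is such a member
for every smaller $s\ge0$ too.

Choose $v_1,\dots,v_n$ successively, so that $v_i$ minimizes $s(v)$
outside $W_{i-1}=\langle v_1,\dots,v_{i-1}\rangle$. Put $s_i=s(v_i)$.
Then $s_1\le\dots\le s_n\le E$, and
\begin{equation}\label{ZerosEq}
\text{all common zeros of }B_{g,s_i}\text{ lie in }W_{i-1}.
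\end{equation}

In the coordinates given by this basis, the $i$-th variable has exponent
at most $s_i$ in every monomial of every member of $B_g$. For suppose that
it has exponent $s$ in a monomial of a homogeneous member. Differentiate
according to the exponents of the other variables in that monomial. The
result belongs to $B_{g,s}$ and does not vanish at $v_i$, so $s\le s_i$.
Hence $\dim B_g\le\prod(s_i+1)$.

Take $D\ge|J|$ so large that this bound and \eqref{LargeEq} force
$s_1\ge1$. The flag $(W_i)$ and the numbers $\lambda_i=s_i/E$ form our box
at $g$. Since $s_i+1\le2s_i$ and $E\le2D$, (i) follows.

\step3 Let $U\subset T_gV$ have dimension $e\ge1$, and let
$i_1<\dots<i_e$ be the indices which occur in $\vol(U)$. Then
$\dim(U\cap W_{i_j-1})=j-1$. Choose generic $f_j\in B_{g,s_{i_j}}$ for
$j=e,e-1,\dots,1$ in turn. By \eqref{ZerosEq}, $f_j$ does not vanish
identically on any $j$-dimensional component of the set of common zeros
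of $f_{j+1},\dots,f_e$ in $U$. So each $f_j$ lowers the dimension of this
cone by one, and at the end only the origin is left. The homogeneous map
$(f_1,\dots,f_e):U\to\C^e$ is therefore finite, of degree
$\prod_js_{i_j}=E^e\vol(U)$.

Subtracting generic constants, we obtain $e$ members of $B_g$ with
$E^e\vol(U)$ simple common zeros on $U$. The $e$-tuples with at least this
many simple common zeros form a constructible set, which is open in the
Euclidean topology. Hence they contain a dense Zariski open subset of
$B_g^e$.

\step4 Let $\dim F=e$. Statement (ii) is trivial for $e=0$, so let
$e\ge1$. Consider the finite-dimensional space of expressions
$\Phi=\sum_\omega\tau^{-\omega}f_\omega$ with $f_\omega\in R_\omega$.
Here $\tau$ is a parameter, and $\omega$ runs over all the values $s-a_g$
with $0\le s\le E$ and $g\in J$. For each $g$ the limit
\[
\Phi^g(u)=\lim_{\tau\to0}\tau^{-a_g}\Phi(\pi g+\tau u)
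\]
exists, and $\Phi\mapsto\Phi^g$ is a linear map onto $B_g$. Choose
$\Phi_1,\dots,\Phi_e$ generically. By Step~3, for all $g\in J\cap F$ at
once, $\Phi_1^g,\dots,\Phi_e^g$ have at least $E^e\vol(T_gF)$ simple
common zeros on $T_gF$.

Near $g$, parametrize $F$ by a holomorphic map $\psi$ on a neighborhood
of $0$ in $T_gF$, with $\pi\psi(u)=\pi g+u+O(|u|^2)$. Then
$\tau^{-a_g}\Phi_j(\pi\psi(\tau u))$ tends to $\Phi_j^g(u)$ uniformly on
compact sets, and simple zeros persist under such a perturbation. So, for
small $\tau\ne0$, the polynomials $\Phi_j\circ\pi$ have at least
$E^e\vol(T_gF)$ isolated common zeros on $F$ close to $g$. By B\'ezout's
inequality they have at most $E^e\deg F$ isolated common zeros on the
whole of $F$. This proves (ii).
\end{proof}

We shall combine this with the following inequality. Its hypothesis is
the dimension condition of the Brascamp--Lieb inequalities \cite{BCCT}.

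\begin{lem}\label{BLLem}
Let $U_j$ be subspaces of $T$, and let $\theta_j\ge0$ be weights with sum
$\theta$. Suppose that $\sum_j\theta_j\dim\bigl(W/(W\cap U_j)\bigr)\ge\dim W$
for every subspace $W$. Then, for every box,
$\prod_j\vol(U_j)^{\theta_j}\ge\vol(T)^{\theta-1}$.
\end{lem}

\begin{proof}
Put $\lambda_{n+1}=1$. Then
$-\log\vol(U)=\sum_i\log(\lambda_{i+1}/\lambda_i)\dim(U\cap W_i)$, and the
coefficients are non-negative. The hypothesis says that
$\sum_j\theta_j\dim(U_j\cap W_i)\le(\theta-1)\dim W_i$.
\end{proof}

\subsection{Balanced sets and the ``Joints Lemma''.}\label{BalSect}

Call a finite non-empty set $Y\subset\R^d$ \emph{balanced} if
\[
\frac{\mu}{|Y|}\sum_{p\in Y}\dim W(p)\ge\dim W
\qquad\text{for every subspace }W\subset\g .
\]

\begin{lem}\label{SimplexBalLem}
For the group of isometries, and affinely independent $p_0,\dots,p_d$, we
have $\sum_i\dim W(p_i)\ge2\dim W$ for all $W\subset\g$. In other words,
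$\{p_0,\dots,p_d\}$ is balanced.
\end{lem}

\begin{proof}
The members of $\g$ are the fields $\xi(p)=Ap+b$ with $A$ skew-symmetric.
Put $\tilde A=\bigl(\begin{smallmatrix}A&b\\-b^T&0\end{smallmatrix}\bigr)$
and $\tilde p=(p,1)$. The functionals
$\omega_{ij}=\tilde p_i^{\,T}\tilde A\tilde p_j$, $i<j$, are coordinates on
$\g$. If $\xi(p_i)=0$ then $\tilde A\tilde p_i=0$, so all the coordinates
with index $i$ vanish at $\xi$. Choose $\dim W$ coordinates which are
independent on $W$, and view them as the edges of a graph on
$\{0,\dots,d\}$. Then $\dim W(p_i)$ is at least the degree of the
vertex $i$.
\end{proof}

\begin{lem}\label{GenBalLem}
For every $G$ there are a real polynomial $f_0\ne0$ and constants
$D_0,\eta>0$ with the following property. If $Y\ne\emptyset$ avoids
$Z(f_0)$, and $|Y\cap Z(f)|\le\eta|Y|$ for every $f\ne0$ of degree at most
$D_0$, then $Y$ is balanced.
\end{lem}

\begin{proof}
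For each $W$, the real points with $\dim W(p)<\rk W$ are zeros of a
non-zero real polynomial of bounded degree $D_0$, namely the real or the
imaginary part of a minor. The ratio $\dim W/\rk W$ takes finitely many
values. So there is an $\eta>0$ such that $\dim W\le(1-\eta)\mu\rk W$
whenever $W$ is not critical. This settles all such $W$.

Fix a maximal chain $0=V_0\subset\dots\subset V_r$ of critical subspaces.
Choose $f_0$ so that $\dim V_i(p)=\rk V_i$ for all $i$ when
$p\notin Z(f_0)$. Let $W$ be critical. By Proposition~\ref{CritProp},
$W\subset V_r$, and $(W\cap V_i)+V_{i-1}$ is either $V_{i-1}$ or $V_i$.
Let $I$ be the set of those $i$ for which it is $V_i$. For $i\in I$ the
space $(W\cap V_i)(p)$ maps onto $V_i(p)/V_{i-1}(p)$, and
$(W\cap V_{i-1})(p)$ lies in the kernel. Hence, for $p\notin Z(f_0)$,
\[
\mu\dim W(p)\ge\mu\sum_{i\in I}(\rk V_i-\rk V_{i-1})
=\sum_{i\in I}\dim(V_i/V_{i-1})=\dim W.\qedhere
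\]
\end{proof}

For $p,q\in\R^d$ let $F_{pq}=\{\phi\in\GG\,;\,\phi(p)=q\}$. If it is not
empty, it is a coset of the stabilizer of $p$, hence smooth and of pure
dimension. Its degree is $O(1)$ by \eqref{ChartEq} and B\'ezout's
inequality. When $T_\phi\GG$ is identified with $\g$ by left translation,
$T_\phi F_{pq}$ becomes $\g_p=\{\xi\,;\,\xi(p)=0\}$. Note that
$W/(W\cap\g_p)\cong W(p)$.

\begin{lem}[Joints Lemma]\label{JointsLem}
Let $\P_1,\P_2\subset\R^d$ be finite. Suppose we are given $M$ pairs
$(\phi,Y)$ with $\phi\in G$, with $Y\subset\P_1$ balanced, and with
$\phi(Y)\subset\P_2$. Suppose that the sets $Y$ paired with the same
$\phi$ are disjoint. Then $M=O\bigl((|\P_1||\P_2|)^\mu\bigr)$.
\end{lem}

\begin{proof}
Apply the Box Lemma in $\GG$ to the at most $M$ elements $\phi$ which
occur. By Lemma~\ref{BLLem}, with weights $\mu/|Y|$, each pair $(\phi,Y)$
has a point $p\in Y$ with
$\vol(T_\phi F_{p\,\phi(p)})\ge(c_n/M)^{1-1/\mu}$. The resulting pairs
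$(\phi,p)$ are distinct. Summing (ii) over all $F_{pq}$ with
$p\in\P_1$, $q\in\P_2$, we get $M(c_n/M)^{1-1/\mu}=O(|\P_1||\P_2|)$.
\end{proof}

Proposition~\ref{SpanProp} follows from Lemmata~\ref{SimplexBalLem}
and~\ref{JointsLem}, with $\P_1=\P_2=\P$.

\subsection{Proof of the Main Theorem~\ref{MainThm}.}

As in Elekes's planar argument, we find many small non-degenerate
configurations in each rich map and compare this with a bound on their
total number.

After replacing each map by its inverse, we have a finite family $\mathcal F$
of maps $\phi$, each with a proper set $S_\phi\subset\P$ such that
$\phi(S_\phi)\subset\P$. We may assume that $k\le|S_\phi|<2k$, because the
bound can be summed over dyadic ranges. Put
$t=\lfloor\eps k^{1/d}\rfloor$. Here $\eps>0$ is a small constant, and
$k_0$ is so large that $t\ge1$. In Steps 1 and 2 the implied constants do
not depend on $\eps$.

\step1 By (F2) there is an $f\ne0$ of degree at most $t$ with $O(N/t^d)$
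points of $\P$ in each cell. Fix $\phi\in\mathcal F$, and a set $H$ of
$O(k^{1/d})$ hyperplanes separating $S_\phi$. Again by (F2), there is an
$f'\ne0$ of degree at most $t$ each of whose cells meets $O(1/\eps)$
members of $H$. Choose a chart \eqref{ChartEq} with
$A_0(\phi,\cdot)\not\equiv0$, and put
\[
f_\phi(p)=f_0(p)\,f'(p)\,f(p)\,A_0(\phi,p)^{t+1}f(\phi(p)).
\]
This is a polynomial of degree $O(t)$. It is non-zero, since $\phi$ is
birational. Every cell of $f_\phi$ lies in a cell of $f$, and is mapped by
$\phi$ into a cell of $f$.

\step2 The cells of $f_\phi$ cut $S_\phi\setminus Z(f_\phi)$ into $O(t^d)$
pieces $Y$. A hyperplane which separates two points of a cell meets that
cell, so each piece is separated by $O(1/\eps)$ hyperplanes. By
Lemma~\ref{HypLem} a piece has $O(\eps^{-d})$ points, and only
$O(\eps^{1-d})$ of them lie on any hypersurface of degree at most $D_0$.
By Lemma~\ref{GenBalLem}, a piece which is not balanced therefore has
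$O(\eps^{1-d})$ points. Together these pieces contain
$O(t^d\eps^{1-d})=O(\eps k)$ points. By Lemma~\ref{HypLem} again,
$Z(f_\phi)$ contains $O(tk^{1-1/d})=O(\eps k)$ points of $S_\phi$.

Now fix $\eps$ so small that at least $k/2$ points are left. They lie in
balanced pieces of bounded size. So each $\phi$ has $\Omega(k)$ disjoint
balanced pieces.

\step3 Sort the pairs $(\phi,Y)$ with $Y$ balanced according to the two
cells of $f$ which contain $Y$ and $\phi(Y)$. Apply the Joints Lemma to
each of the $O(t^{2d})$ pairs of cells. Since $t^d=\Theta(k)$,
\[
k\,|\mathcal F|=O\bigl(k^2(N/k)^{2\mu}\bigr).
\]
This is the assertion, as $\alpha=2\mu$. \qed

\subsection{Small balls and successive minima.}

From now on $G$ is the group of isometries and $d\ge2$. Given a set $H$ of
hyperplanes, the \emph{$H$-distance} of two points off these hyperplanes
is the number of members of $H$ which separate them.

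Let $\P$ be a proper set of $N$ points. Fix a separating set $H$ in general
position, with $d\le|H|=O(N^{1/d})$. Write $B_\rho(p)$ for the set of
points of $\P$ at $H$-distance at most $\rho$ from $p$. Elekes \cite{El}
showed for $d\le3$ that most such balls are small. The following
substitute holds in every dimension. Its proof uses the sampling method of
Clarkson and Shor \cite{CS}. Put $\delta=1/(4d-2)$.

\begin{lem}[Small Ball Lemma]\label{BallLem}
There is a subset $\P'\subset\P$ with $|\P'|\ge N/2$ such that, for all
$p\in\P'$, all $\rho\in\{1,2,4,\dots\}$ and all Euclidean spheres $\Sigma$,
\[
|B_\rho(p)|=O(\rho^{(1+\delta)d}),\qquad
|B_\rho(p)\cap\Sigma|=O(\rho^{(1+\delta)(d-1)}).
\]
\end{lem}

\begin{proof}
For $\rho>|H|$ this follows from Lemma~\ref{HypLem}, so let
$\rho\le|H|$. Put each member of $H$ into a random set $R$, independently,
with probability $1/(2\rho)$. Let $\Gamma(p)$ be the open cell of $R$
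which contains $p$. Let $\chi_\rho(p)$ be the number of members of $H$
which meet $\Gamma(p)$.

\step1 Fix $e\in H$. We claim that the expected number of $p\in\P$ for
which $e$ meets $\Gamma(p)$ is $O(\rho|H|^{d-1})$.

Assign to each $p$ a vertex $v$ of its cell in the arrangement of $H$.
Each vertex is used at most $2^d$ times, and $O(|H|^{d-1})$ vertices lie on
$e$. For any other vertex $v$, let $H_v$ consist of the $d$ hyperplanes
through $v$. Let $E_v$ be the event that $e$ meets the open cell of
$R\setminus H_v$ containing $v$. If $e$ meets $\Gamma(p)$, then $E_v$
occurs for the vertex $v$ assigned to $p$.

The event $E_v$ is independent of the event $H_v\subset R$. If both occur,
then $v$ is a vertex of a cell of $R$ met by $e$. So (F4) gives
\[
(2\rho)^{-d}\sum_v\Pr(E_v)=O\bigl(\Ex(|R|+1)^{d-1}\bigr)
=O\bigl((|H|/\rho)^{d-1}\bigr),
\]
which proves the claim.

\step2 Summing over $e$, we get $\sum_p\Ex\chi_\rho(p)=O(\rho N)$. Since
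$\sum_\rho\rho^{-\delta}$ converges, at least half of the points satisfy
$\Ex\chi_\rho(p)=O(\rho^{1+\delta})$ for all $\rho$ at once. These points
form $\P'$.

Let $p\in\P'$ and $Y\subset B_\rho(p)$. Each point of $Y$ lies in
$\Gamma(p)$ with probability at least $1/2$. So, with probability at
least $1/3$, a quarter of $Y$ lies there. Also
$\chi_\rho(p)\le4\Ex\chi_\rho(p)$ with probability at least $3/4$. These
two events can occur together, so a quarter of $Y$ is separated by
$O(\rho^{1+\delta})$ hyperplanes. Apply Lemma~\ref{HypLem}, first with
$Y=B_\rho(p)$ and then with $Y=B_\rho(p)\cap\Sigma$.
\end{proof}

The next lemma plays the role of Minkowski's second theorem, for a set
which need not resemble a lattice.

\begin{lem}[Successive Minima Lemma]\label{MinimaLem}
Let $h$ be a power of two. Let $S$ be a set of $k\le h^d$ points,
separated by a set $H'$ of at most $h$ hyperplanes. Put $K=h^d/k$ and
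$L=\log^d(4K)$. There are powers of two $1\le r_1\le\dots\le r_d\le h$
with
\[
r_1r_2\cdots r_d=O(KL),
\]
and $\Omega(k/L)$ points $p\in S$, called \emph{anchors}, with the
following property. Whenever $r_l<h$, every $(l-1)$-flat through $p$
misses $\Omega(r_l^d/(KL))$ points of $S$ at $H'$-distance at most $r_l$
from $p$.
\end{lem}

\begin{proof}
Let $\theta=c/L$ with a small constant $c>0$. For $p\in S$ let
$\rho_l(p)$ be the least power of two $\rho<h$ such that every
$(l-1)$-flat through $p$ misses at least $\theta\rho^d/K$ points of $S$
within $H'$-distance $\rho$ of $p$. If there is none, put $\rho_l(p)=h$.
Clearly $\rho_1(p)\le\dots\le\rho_d(p)$.

\step1 For powers of two $r_1\le\dots\le r_d\le h$ we show that
\begin{equation}\label{MinkEq}
\#\{p\in S\,;\ \rho_l(p)\ge r_l\text{ for all }l\}
=O\Bigl(\frac{h^d}{r_1\cdots r_d}+\theta k\Bigr),
\end{equation}
with a constant independent of $c$. Put $r_{d+1}=h$. Start with the set on
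the left as a single part, and proceed through $l=d,d-1,\dots,1$.

At the start of stage $l$, each part lies in an $l$-flat, and at most
$r_{l+1}$ members of $H'$ have points of it on both sides. Use (F3) in this
flat to cut the part into $O((r_{l+1}/r_l)^l)$ smaller parts, for each of
which there are at most $r_l/2$ such hyperplanes. The number of parts is now
\[
O\Bigl(\frac{h^d}{r_l^{\,l}\,r_{l+1}\cdots r_d}\Bigr)=O(h^d/r_l^d).
\]
If $r_l=1$, they are singletons. Otherwise pick a point $p$ in each part.
The part lies within $H'$-distance $r_l/2<\rho_l(p)$ of $p$. So some
$(l-1)$-flat contains all but at most $\theta r_l^d/K$ of its points, and
we discard the exceptions. In all, $O(\theta k)$ points are discarded at
this stage. After the last stage every part is a single point, and
\eqref{MinkEq} follows.

\step2 Apply \eqref{MinkEq} to sequences $(1,\dots,1,r)$. It shows that at
least half of the points have $\rho_d(p)=O(K)$. For these points the
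sequence $(\rho_l(p))_l$ takes $O(L)$ values. So one value $(r_l)_l$ is
taken by $\Omega(k/L)$ points, with a constant independent of $c$. These
are the anchors. If $c$ is small, they outnumber twice the second term of
\eqref{MinkEq}. Hence $k/L=O(h^d/(r_1\cdots r_d))$.
\end{proof}

Finally we need a variant of the Joints Lemma in which each vertex of a
simplex has its own supply of pairs.

\begin{lem}\label{PinLem}
Let $p_0,q_0\in\R^d$, let $X_1,\dots,X_d\subset\R^d\times\R^d$ be finite,
and let $m_1,\dots,m_d>0$. Let $J$ be a finite set of isometries with
$\phi(p_0)=q_0$. Suppose that for every $\phi\in J$, every $l$, and every
$(l-1)$-flat $\Lambda$ through $p_0$, at least $m_l$ pairs
$(p,\phi(p))\in X_l$ have $p\notin\Lambda$. Then
$|J|=O\bigl(\prod_l(|X_l|/m_l)^{1/2}\bigr)$.
\end{lem}

\begin{proof}
Apply the Box Lemma to $J$ in $V=F_{p_0q_0}$. The non-empty sets
$V\cap F_{pq}$ are cosets of subgroups, of bounded degree. By (ii) and
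Markov's inequality there is a $\phi\in J$ such that, for all $l$,
\[
\sum_{p\,:\ (p,\phi(p))\in X_l}\vol(\g_{p_0}\cap\g_p)=O(|X_l|/|J|),
\]
the volumes being taken at $\phi$. Choose $p_1,\dots,p_d$ in turn, with
$p_l$ outside the flat spanned by $p_0,\dots,p_{l-1}$ and with
$\vol(\g_{p_0}\cap\g_{p_l})=O(|X_l|/(m_l|J|))$. For $W\subset\g_{p_0}$,
Lemma~\ref{SimplexBalLem} gives $\sum_{l\ge1}\frac12\dim W(p_l)\ge\dim W$.
So Lemma~\ref{BLLem} applies with $\theta=d/2\ge1$, and yields
\[
(c_n/|J|)^{d/2-1}
=O\Bigl(|J|^{-d/2}\prod_l(|X_l|/m_l)^{1/2}\Bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{SimplexThm}.}

Take $\P'$ from Lemma~\ref{BallLem}. By a \emph{simplex} we now mean an
ordered, affinely independent $(d+1)$-tuple. A hyperplane contains
$O(N^{1-1/d})$ points of $\P$, so $\P'$ spans $\Omega(N^{d+1})$ simplices.
We shall prove that
\begin{equation}\label{EnergyEq}
\P'\text{ spans }O(N^{d+2})\text{ pairs of congruent simplices.}
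\end{equation}
The Cauchy--Schwarz inequality then gives
$\Omega(N^{2d+2}/N^{d+2})=\Omega(N^d)$ congruence classes. Forgetting the
order of the vertices costs only a constant factor.

\step1 For an isometry $\phi$ put $S_\phi=\P'\cap\phi^{-1}(\P')$. The
number in \eqref{EnergyEq} is the sum, over the finitely many $\phi$ for
which $S_\phi$ spans $\R^d$, of the number of simplices in $S_\phi$.

Let $n_0=|S_\phi|$. For $1\le l\le d$ let $n_l$ be the least number of
points of $S_\phi$ missed by an $(l-1)$-flat, and let $\Lambda_l$ be a
flat which attains it. Then $n_0\ge n_1\ge\dots\ge n_d\ge1$. A simplex has
at least $d+1-l$ vertices off $\Lambda_l$. Going from $l=d$ down to $l=1$,
we can thus select distinct vertices, one off each $\Lambda_l$. Hence
$S_\phi$ spans at most $(d+1)!\,n_0n_1\cdots n_d$ simplices.

Fix a power of two $h\ge2|H|$ with $N\le h^d=O(N)$. Sort the isometries
into classes according to the powers of two $1\le Q_0\le\dots\le Q_d$ with
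$Q_l\le h^d/n_l<2Q_l$. In Steps 2 and 3 we fix one class, and
$\lessapprox$ denotes an inequality up to a factor
$O(\log^{O(1)}(2Q_d))$.

\step2 Apply Lemma~\ref{MinimaLem} to each $S_\phi$, with
$H'=H\cup\phi^{-1}(H)$. We get a sequence $(r_l)$ with
$r_1\cdots r_d\lessapprox Q_0$, and $\gtrapprox N/Q_0$ anchors. The number
of possible sequences is $\lessapprox1$.

Fix the sequence and two points $p_0,q_0\in\P'$. Let $J$ consist of those
$\phi$ in the class which have this sequence, have $p_0$ as an anchor, and
map $p_0$ to $q_0$. Put
\[
X_l=\{(p,q)\in B_{r_l}(p_0)\times B_{r_l}(q_0)\,;\ |p-p_0|=|q-q_0|\}.
\]
Given $p$, the point $q$ lies on a sphere. So Lemma~\ref{BallLem} gives
\[
|X_l|=O\bigl(r_l^{(1+\delta)(2d-1)}\bigr)=O\bigl(r_l^{2d-1/2}\bigr).
\]

If $\phi\in J$, and $p\in S_\phi$ is within $H'$-distance $r_l$ of $p_0$,
then $(p,\phi(p))\in X_l$. Therefore the hypothesis of Lemma~\ref{PinLem}
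holds with some $m_l\gtrapprox r_l^d/Q_l$. For $r_l<h$ this is the anchor
property, together with $Q_0\le Q_l$. For $r_l=h$ the whole of $S_\phi$ is
within that distance, and every $(l-1)$-flat misses at least
$n_l>h^d/(2Q_l)$ of its points. We conclude that
\[
|J|^2\lessapprox\prod_{l=1}^dr_l^{d-1/2}Q_l
\lessapprox Q_0^{d-1/2}\,Q_1\cdots Q_d
\le(Q_1\cdots Q_d)^2\,Q_d^{-1/2}.
\]

\step3 Sum over the sequences and over the at most $N^2$ pairs $p_0,q_0$.
Each $\phi$ is counted once for each of its anchors. So the class has
\[
\lessapprox N\,Q_0Q_1\cdots Q_d\;Q_d^{-1/4}
\]
members. By Step~1 each of them contributes
$O(N^{d+1}/(Q_0Q_1\cdots Q_d))$ simplices. Thus the whole class
contributes $\lessapprox N^{d+2}Q_d^{-1/4}$.

At most $(j+1)^d$ classes have $Q_d=2^j$. Since
$\sum_j(j+1)^{O(1)}2^{-j/4}$ converges, \eqref{EnergyEq} follows. \qed

\end{document}
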